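\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\setlist[enumerate]{label=$(\arabic*)$}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ch}{ch}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\V}{\mathscr{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
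\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hc}{\widehat{c}_2}

\title[Miyaoka--Yau inequality and rational curves]
{The Miyaoka--Yau inequality and rational curves on Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Miyaoka--Yau inequality for every klt Fano variety, with no
assumption on canonical metrics, K-stability or the Picard number. It has no
correction term. Instead, the number $n+1$ is replaced by the least
anticanonical degree of a rational curve through a very general point. Equality
holds only for projective space. The inequality extends to varieties with nef
anticanonical divisor and to mixed polarizations. For manifolds and ample
polarizations, equality then characterizes finite \'etale quotients of
projective bundles over abelian varieties. The proof rests on a sharp bound for
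the maximal slope of the canonical extension sheaf of any polarized normal
variety, which we obtain by bend-and-break on the affine cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Miyaoka--Yau inequality goes back to Miyaoka \cite{Miy77} for surfaces of
general type and to Yau \cite{Yau77} for canonically polarized manifolds. For an
$n$-dimensional Fano manifold $X$ it reads
\begin{equation}\label{eq-MY}
\bigl(2(n+1)c_2(X)-nc_1(X)^2\bigr)\cdot c_1(X)^{n-2}\ge0 .
\end{equation}
It holds when $X$ is K\"ahler--Einstein \cite{CO75} and, with the orbifold Chern
class $\hc$, for K-semistable klt Fano varieties \cite{GKP22,DGP24}. Under these
assumptions, equality singles out $\PP^n$ and its quasi-\'etale quotients.

For arbitrary Fano manifolds, \eqref{eq-MY} fails already in dimension four. Two
substitutes have been studied. Hisamoto and Iwai add a correction term. It is
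expressed by the delta invariant in \cite{HI26a}, and by the soliton vector field
in their equivariant inequality for K\"ahler--Ricci solitons \cite{HI26b}. They
also show that the correction is needed even when a soliton exists. The other
substitute is the Kawamata--Miyaoka type inequality
$c_1^n\le b\,\hc\cdot c_1^{n-2}$; see \cite{IJL23,LL23}. Here H.~Liu
\cite{Liu26} obtained $b=2(1+\epsilon)/\epsilon$ for $\epsilon$-lc varieties with
nef anticanonical divisor, and thus $b=4$ for manifolds.

We show that \eqref{eq-MY} holds for all Fano varieties, together with its
equality case, once $n+1$ is read as the anticanonical degree of a line in
$\PP^n$. For a nef divisor $L$ on a projective variety $X$, set
\[
\ell(L)\coloneqq\inf\{L\cdot R\mid R\text{ is a rational curve through a very
general point of }X\},
\]
and write $\ell(X)\coloneqq\ell(-K_X)$ when $-K_X$ is nef.

\begin{thm}[{= Theorem \ref{thm-Fano}}]\label{thm-main-Fano}
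Let $X$ be a klt Fano variety of dimension $n\ge2$, and set $\ell=\ell(X)$. Then
\begin{equation}\label{eq-main}
\bigl(2\ell\,\hc(X)-(\ell-1)c_1(X)^2\bigr)\cdot c_1(X)^{n-2}\ge0,
\end{equation}
and equality holds if and only if $X\cong\PP^n$.
\end{thm}

In particular, every Fano manifold of pseudoindex $\iota$ satisfies
\[
\bigl(2\iota\,c_2(X)-(\iota-1)c_1(X)^2\bigr)\cdot c_1(X)^{n-2}\ge0,
\]
again with equality only for $\PP^n$. For manifolds of Picard number one, where
slopes can be computed on a single free rational curve, bounds depending on the
index or on minimal rational curves were obtained in \cite{Liu17,LL23}.

The inequality \eqref{eq-main} is a case of the following theorem.

\begin{thm}[{= Theorems \ref{thm-mixed} \& \ref{thm-equality}}]\label{thm-main-nef}
Let $X$ be a uniruled projective klt variety of dimension $n\ge2$ with $-K_X$
nef, and set $\ell=\ell(X)$. Then for all nef divisors $H_1,\dots,H_{n-2}$,
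\begin{equation}\label{eq-main-nef}
\bigl(2\ell\,\hc(X)-(\ell-1)c_1(X)^2\bigr)\cdot H_1\cdots H_{n-2}\ge0 .
\end{equation}
If $X$ is smooth and the $H_i$ are ample, then equality holds if and only if a
finite \'etale cover of $X$ is a $\PP^{\ell-1}$-bundle over an abelian variety,
which may be a point.
\end{thm}

Thus the constant in \eqref{eq-main-nef} is optimal for every $n$ and every
integer $3\le\ell\le n+1$. If $X$ has canonical singularities, then $\ell\ge2$,
so \eqref{eq-main-nef} contains the case $\epsilon=1$ of \cite[Theorem
1.2]{Liu26}. The equality statement extends Ou's classification of manifolds with
nef anticanonical bundle and vanishing $c_2$ \cite[Theorem 1.8]{Ou23}.

One may also ask how far the original inequality \eqref{eq-MY} can fail. The
defect is bounded by the product of two quantities. One measures K-instability,
and the other measures the distance of $\ell(X)$ from Mori's bound $n+1$.

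\begin{thm}[{= Theorem \ref{thm-delta}}]\label{thm-main-delta}
Let $X$ be a klt Fano variety of dimension $n\ge2$, and set
$\delta'(X)\coloneqq\min\{1,\delta(X)\}$. Then
\[
\bigl(2(n+1)\hc(X)-nc_1(X)^2\bigr)\cdot c_1(X)^{n-2}
\ge-\bigl(1-\delta'(X)\bigr)\Bigl(\frac{n+1}{\ell(X)}-1\Bigr)c_1(X)^n .
\]
\end{thm}

Equality holds for all $\PP(1,\dots,1,q,\dots,q)$ by Example \ref{ex-wps}. The
bound $-n(1-\delta'(X))^2c_1(X)^n$ of \cite{HI26a} is attained on such a space
only when the weight $q>1$ occurs once.

We now describe the proofs. Following Tian \cite{Tia92} and
\cite{HI26a,HI26b,Liu26}, we apply Langer's inequality to the canonical extension
sheaf
\[
0\longrightarrow\cO_X\longrightarrow\V_L\longrightarrow T_X\longrightarrow0
\]
with extension class $c_1(L)$. Hisamoto and Iwai control its slopes by the delta
invariant or by a soliton. H.~Liu observed that, by generic nefness, an upper
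bound for the maximal slope is enough, and he found one by studying
destabilizing subsheaves of rank one. Our main tool is a sharp bound for
subsheaves of every rank. It needs no hypothesis on $K_X$ and none on the
singularities beyond normality.

\begin{thm}[{= Theorem \ref{thm-slope}}]\label{thm-main-slope}
Let $X$ be a normal projective variety of dimension $n\ge2$. Let
$L,H_1,\dots,H_{n-1}$ be ample divisors, and set $\gamma=H_1\cdots H_{n-1}$. Then
\[
\mu_\gamma^{\max}(\V_L)\le\frac{L\cdot\gamma}{\ell(L)},
\]
where the right-hand side is $0$ if $X$ is not uniruled.
\end{thm}

This is a form of the Miyaoka--Mori theorem \cite{MM86} in which no dimensional
constant occurs. For complete intersection curves, the constant $n+1$ of
Jovinelly--Lehmann--Riedl \cite{JLR25} reappears as the rank of $\V_L$. Likewise
the constant $r+1$ for foliations of rank $r$ (see \cite[Section 3.1]{LGS26})
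reappears as the rank of the preimage of the foliation in $\V_L$. These constants
do not suffice for Theorem \ref{thm-main-slope}, because a subsheaf of rank $r$
which meets $\cO_X$ trivially requires the constant $r$.

To treat all subsheaves at once, we regard the maximal destabilizing subsheaf of
$\V_L$ as a foliation on the affine cone over $X$. We deform a lifted curve along
its leaves, which are algebraic by the argument of Bogomolov--McQuillan and Bost
\cite{BM16,Bos01}. The deformations lie in a vector space, so a one-parameter
family must have a pole. At the pole, rational curves split off at all the fixed
points simultaneously. Lifts of curves to a twisted affine cone are also used in
the recent constructions of rational curves in \cite{DGG26,CT26}.

Section \ref{sec-prelim} collects the definitions and the known slope estimates.
In Section \ref{sec-BB} we carry out bend-and-break on the cone, and in Section
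\ref{sec-slope} we deduce Theorem \ref{thm-main-slope}. Section \ref{sec-MY}
contains the Chern class inequalities and their equality cases. Section
\ref{sec-examples} discusses sharpness.

\medskip
\noindent{\bfseries Notation and conventions.}
The base field is $\C$, except in Section \ref{sec-BB}. Nef and ample divisors
are $\Q$-Cartier $\Q$-divisors. The sheaf $T_X$ is the reflexive tangent sheaf.
The class $\hc$ is the orbifold second Chern class of \cite{GKPT19}, which equals
$c_2$ on a manifold. A $\PP^k$-bundle is a smooth projective morphism all of
whose fibers are isomorphic to $\PP^k$, and $\PP(E)$ parametrizes rank one
quotients of $E$.

\section{Canonical extension sheaf and Langer's inequality}\label{sec-prelim}

\subsection{Minimal degree of rational curves}

Let $X$ be a normal projective variety. A numerical class of curves is
\emph{covering} if the rational curves in this class sweep out a dense subset of
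$X$.

\begin{defn}
For a nef divisor $L$, let $\ell(L)$ be the infimum of $L\cdot\alpha$ over all
covering classes $\alpha$. We set $\ell(L)=\infty$ if $X$ is not uniruled.
\end{defn}

There are countably many classes of curves, and the rational curves in each class
sweep out a constructible set. Hence this agrees with the definition in the
introduction. We use the following elementary facts.
\begin{itemize}
\item If $L'$ is nef, then $\ell(L+L')\ge\ell(L)$.
\item If $L$ is ample and the rational curves with $L\cdot R\le\beta$ sweep out a
dense subset, then $\ell(L)\le\beta$, since they lie in finitely many classes.
\item The number $\ell(X)$ is unchanged by finite \'etale covers, since every map
from $\PP^1$ lifts.
\item If $X$ is canonical, then $\ell(X)\ge2$. Indeed, on a resolution, a
rational curve through a very general point is free \cite[II.3.11]{Kol96}.
\end{itemize}

\subsection{Canonical extension sheaf}

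Let $L$ be a line bundle on $X$, and let $\varpi\colon L^\times\to X$ be the
associated $\Gm$-torsor. Over $X_{\mathrm{reg}}$, the $\Gm$-invariant vector
fields on $L^\times$ form a locally free sheaf of rank $n+1$. It carries a Lie
bracket, and its pullback by $\varpi$ is $T_{L^\times}$.

\begin{defn}[{cf.~\cite{Tia92}, \cite[Section 4]{GKP22}}]
The reflexive extension $\V_L$ of this sheaf to $X$ is the \emph{canonical
extension sheaf} of $(X,L)$.
\end{defn}

The Euler field and the differential of $\varpi$ give an exact sequence
\begin{equation}\label{eq-ext}
0\longrightarrow\cO_X\longrightarrow\V_L\longrightarrow T_X\longrightarrow0
\end{equation}
whose class is a nonzero multiple of $c_1(L)$. It splits wherever $L$ is trivial.
Hence $c_1(\V_L)=c_1(X)$ and $\hc(\V_L)=\hc(X)$ when $X$ is klt. For $m\neq0$,
the $m$-th power map identifies $\V_L$ with $\V_{L^{\otimes m}}$. Therefore
$\V_L$ is defined for every $\Q$-Cartier $\Q$-divisor $L$.

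\subsection{Langer's inequality and lower bounds for slopes}

For a product $\gamma$ of $n-1$ ample divisors and a torsion-free sheaf $\cE$, we
write $\mu_\gamma(\cE)=c_1(\cE)\cdot\gamma/\rk\cE$. The extreme slopes in the
Harder--Narasimhan filtration are $\mu^{\max}_\gamma(\cE)$ and
$\mu_\gamma^{\min}(\cE)$.

\begin{thm}[{\cite[Theorem 5.1]{Lan04}, \cite[Proposition 3.4]{IMM24},
\cite[Theorem 2.2]{Liu26}}]\label{thm-Langer}
Let $\cE$ be a reflexive sheaf of rank $r$ on a projective klt variety of
dimension $n\ge2$. Let $L$ be ample, let $\Omega$ be a product of $n-2$ ample
divisors, and take slopes of $\cE$ with respect to $L\cdot\Omega$. Then
\[
\bigl(2r\hc(\cE)-(r-1)c_1(\cE)^2\bigr)\cdot\Omega
\ge-\frac{r^2}{L^2\cdot\Omega}(\mu^{\max}-\mu)(\mu-\mu^{\min}).
\]
\end{thm}

\begin{thm}\label{thm-lower}
Let $X$ be a projective klt variety of dimension $n\ge 2$.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.4]{Ou23})} If $-K_X$ is nef, then
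$\mu_\gamma^{\min}(T_X)\ge0$ for every product $\gamma$ of $n-1$ ample divisors.
By \eqref{eq-ext}, also $\mu^{\min}_\gamma(\V_L)\ge0$ for every $L$.
\item \textup{(\cite[Theorem 3.1]{HI26a} and the references there)} If $X$ is
Fano and $\gamma=c_1(X)^{n-1}$, then
$\mu_\gamma^{\min}(\V_{-K_X})\ge\frac{\delta'(X)}{n+1}c_1(X)^n$.
\end{enumerate}
\end{thm}

Ou states (1) for $\Q$-factorial varieties and movable classes. The form above
follows by pulling $\gamma$ back to a small $\Q$-factorialization.

\section{Bend-and-break on the affine cone}\label{sec-BB}

\begin{setup}\label{setup-cone}
Let $k$ be an algebraically closed field, and let $X\subset\PP^N_k$ be a closed
subscheme. Let $C$ be a smooth connected projective curve of genus $g$ over $k$,
and let $M$ be a line bundle on $C$. The homogeneous equations of $X$ define a
closed subscheme $\Cone_M(X)$ of the total space of $M^{\oplus(N+1)}$. A section
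of $\Cone_M(X)\to C$ is an element $s\in H^0(C,M)^{\oplus(N+1)}$ satisfying these
equations. If $s(c)\ne0$, we get a point $[s(c)]\in X$. Degrees of curves in $X$
are taken in $\PP^N$.
\end{setup}

\subsection{Breaking}

In the next lemma we fix the vectors $s_t(c_i)$, and not only their images in
$X$.

\begin{lem}\label{lem-break}
Assume Setup \ref{setup-cone}. Let $(s_t)_{t\in T}$ be a nonconstant family of
sections of $\Cone_M(X)$ over a smooth connected curve $T$, one of which vanishes
nowhere. Let $c_1,\dots,c_b\in C$ be distinct points such that each $s_t(c_i)$ is
independent of $t$, and set $x_i=[s_t(c_i)]$. Then there are rational curves
$R_i\subset X$ with $x_i\in R_i$ and
\[
\sum_{i=1}^b\deg R_i\le\deg M .
\]
\end{lem}

\begin{proof}
After shrinking $T$, no $s_t$ has a zero. The map
$s\colon T\to H^0(C,M)^{\oplus(N+1)}$ is nonconstant and its target is a vector
space. So it has a pole, of order $m\ge1$, at some point $\infty$ of the smooth
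compactification of $T$. Let $u$ be a local parameter at $\infty$. Let
$T'\subset T\cup\{\infty\}$ be an open neighborhood of $\infty$ on which $u$ is
regular and has no other zero.

The tuple $s'\coloneqq u^ms$ is regular on $C\times T'$, and $s'_\infty\neq0$.
Hence its zero locus is a finite subset of $C\times\{\infty\}$. This set contains
every $(c_i,\infty)$, because $s'_t(c_i)$ is $u(t)^m$ times a constant vector.

Let $\rho\colon S\to C\times T'$ be a sequence of point blow-ups over this set
such that the ideal generated by $s'$ becomes $\cO_S(-E)$ for an effective
divisor $E$. Then $s'$ defines a morphism $\varphi\colon S\to X$ with
$\varphi^*\cO(1)=\rho^*\mathrm{pr}_C^*M\otimes\cO_S(-E)$. Let $E_i\ne0$ be the
part of $E$ over $(c_i,\infty)$. Since exceptional curves have a negative
definite intersection matrix,
\[
\varphi^*\cO(1)\cdot E_i=-E_i^2>0 .
\]
So $\varphi$ does not contract the tree of rational curves
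$\rho^{-1}(c_i,\infty)$. This tree meets the strict transform of
$\{c_i\}\times T'$, which is mapped to $x_i$. As the tree is connected, it has a
component $\Gamma_i$ whose image is a curve $R_i$ through $x_i$.

The $\Gamma_i$ are distinct components of the fiber of $S\to T'$ over $\infty$.
The globally generated line bundle $\varphi^*\cO(1)$ has degree $\deg M$ on every
fiber. Therefore
$\sum_i\deg R_i\le\sum_i\varphi^*\cO(1)\cdot\Gamma_i\le\deg M$.
\end{proof}

\subsection{Bending}

\begin{prop}\label{prop-bend}
Assume Setup \ref{setup-cone} with $\operatorname{char}k=p>0$. Let
$\nu\colon Z\to\Cone_M(X)$ be a finite morphism, and let $\tau\colon C\to Z$ be a
section such that
\begin{enumerate}
\item $\sigma\coloneqq\nu\circ\tau$ vanishes nowhere,
\item $Z\to C$ is smooth of relative dimension $r\ge1$ along $\tau(C)$, and
\item $\mu\coloneqq\frac1r\deg\tau^*T_{Z/C}>0$.
\end{enumerate}
Then for all but finitely many $c\in C(k)$, the point $[\sigma(c)]$ lies on a
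rational curve in $X$ of degree at most $\deg M/\mu$.
\end{prop}

\begin{proof}
Set $e=\deg M$, and suppose that the conclusion fails for all $c$ in an infinite
set $B\subset C(k)$. Choose a power $q$ of $p$ so large that
\begin{equation}\label{eq-b}
b\coloneqq\lfloor q\mu\rfloor-g\ge1
\quad\text{and}\quad
\frac{qe}{b}<\Bigl\lfloor\frac e\mu\Bigr\rfloor+1 .
\end{equation}
Let $F\colon C'\to C$ be the $k$-linear Frobenius morphism of degree $q$. The
curve $C'$ has genus $g$. By base change we get a finite morphism
$Z'=Z\times_CC'\to\Cone_{F^*M}(X)$ and a section $\tau'$ of $Z'\to C'$. Choose
distinct points $c_1,\dots,c_b\in F^{-1}(B)$.

The curve $\tau'(C')$ has a smooth quasi-projective neighborhood in $Z'$. Blow
this neighborhood up at the points $\tau'(c_i)$. The strict transform of
$\tau'(C')$ has normal bundle
$\mathcal N=(F^*\tau^*T_{Z/C})(-c_1-\dots-c_b)$, and
\[
\chi(C',\mathcal N)=r(q\mu-b+1-g)\underset{\eqref{eq-b}}{\ge}r>0 .
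\]
The Hilbert scheme of the blow-up has dimension at least $\chi(C',\mathcal N)$ at
this curve \cite[I.2]{Kol96}. Nearby curves are again sections over $C'$, and
they have intersection number one with each exceptional divisor. We thus obtain a
nonconstant family $(\tau_t)_{t\in T}$ of sections of $Z'\to C'$ over a smooth
connected curve. It contains $\tau'$ and satisfies $\tau_t(c_i)=\tau'(c_i)$.

Since $Z'$ is finite over $\Cone_{F^*M}(X)$, the induced family of sections of
the cone is still nonconstant. By Lemma \ref{lem-break}, one of the points
$[\sigma(F(c_i))]$ lies on a rational curve of degree at most $qe/b$. This degree
is an integer, so it is at most $\lfloor e/\mu\rfloor$ by \eqref{eq-b}. This
contradicts $F(c_i)\in B$.
\end{proof}

\section{Slope estimate of the canonical extension sheaf}\label{sec-slope}

\begin{thm}\label{thm-slope}
Let $X$ be a normal projective variety of dimension $n\ge2$. Let
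$L,H_1,\dots,H_{n-1}$ be ample divisors, and set $\gamma=H_1\cdots H_{n-1}$. If
$\mu^{\max}_\gamma(\V_L)>0$, then a general point of $X$ lies on a rational curve
$R$ with
\[
L\cdot R\le\beta\coloneqq\frac{L\cdot\gamma}{\mu^{\max}_\gamma(\V_L)} .
\]
In particular, $\mu_\gamma^{\max}(\V_L)\le L\cdot\gamma/\ell(L)$ always holds.
\end{thm}

\begin{proof}
The statement is unchanged if $L$ is replaced by a multiple. So we may assume
that $X\subset\PP^N$ and $L=\cO_X(1)$. Let $\cG\subset\V_L$ be the maximal
destabilizing subsheaf, and let $r$ be its rank. Let $U\subset X_{\mathrm{reg}}$
be the open set on which $\V_L/\cG$ is locally free. Its complement in $X$ has
codimension at least two.

Let $C$ be a general complete intersection of members of $|m_iH_i|$, for suitable
large $m_i$. It is a smooth connected curve in $U$. By the Mehta--Ramanathan
theorem (\cite{MR82}, \cite[Section 5]{Lan04}), the Harder--Narasimhan filtration
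of $\V_L$ restricts to that of $\V_L|_C$. Set $M=L|_C$ and
$\mu=\frac1r\deg\cG|_C$. Then $\cG|_C$ is semistable, $\mu>0$, and
$\deg M/\mu=\beta$.

The union $\Lambda\subset X$ of the rational curves of degree at most $\beta$ is
constructible. If it were not dense, a general $C$ would meet it in a finite set.
So it suffices to show that $\Lambda\cap C$ is infinite.

\smallskip
\noindent\emph{Step 1: a foliation on the cone.}
By the Leibniz rule, the Lie bracket induces an $\cO_U$-linear map
$\bigwedge^2\cG\to\V_L/\cG$ over $U$. On $C$, the source is zero or semistable of
slope $2\mu$, and all slopes of the target are less than $\mu$. So the map
vanishes along $C$. Since such curves cover a dense subset of $U$, the map is
zero. Thus $\cG$ is closed under the bracket.

Let $\widehat U\subset\mathbb A^{N+1}\setminus\{0\}$ be the cone over $U$. It is
the $\Gm$-torsor of $L^{-1}|_U$, so $T_{\widehat U}$ is the pullback of $\V_L$.
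The pullback of $\cG$ is a $\Gm$-invariant regular foliation on $\widehat U$. Now
consider the open subset
\[
\mathcal U\coloneqq\{(c,z)\in\Cone_M(X)\mid z\ne0,\ [z]\in U\}.
\]
It is a locally trivial bundle over $C$ with fiber $\widehat U$ and structure
group $\Gm$. The transition maps preserve invariant vector fields. Hence
$T_{\mathcal U/C}$ is the pullback of $\V_L$ by $(c,z)\mapsto[z]$, and the
pullback of $\cG$ is a regular foliation $\cF\subset T_{\mathcal U/C}$ on
$\mathcal U$.

The homogeneous coordinates restrict to a section $\sigma\colon C\to\mathcal U$
with $[\sigma(c)]=c$. In particular, $\sigma^*\cF\cong\cG|_C$. The curve
$\sigma(C)$ is nowhere tangent to $\cF$. By the Frobenius theorem, the local
leaves through its points form a germ of complex submanifold $W\subset\mathcal U$
along $\sigma(C)$. It has dimension $r+1$, and the normal bundle of $\sigma(C)$
in $W$ is $\cG|_C$. We take $W$ connected.

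\smallskip
\noindent\emph{Step 2: algebraicity of $W$} (cf.~\cite{BM16,Bos01}).
Let $Z_0$ be the Zariski closure of $W$ in $\Cone_M(X)$. It is irreducible. Let
$\overline Z_0$ be a projective compactification of $Z_0$, with an ample line
bundle $A$. A nonzero section of $A^{\otimes m}$ does not vanish identically on
$W$. Filtering by the order of vanishing along $\sigma(C)\subset W$, we get
\[
h^0(\overline Z_0,A^{\otimes m})\le
\sum_{j\ge0}h^0\bigl(C,\sigma^*A^{\otimes m}\otimes\Sym^j(\cG|_C)^\vee\bigr).
\]
The $j$-th bundle on the right is semistable of slope $m\deg\sigma^*A-j\mu$. A
semistable bundle has no sections if its slope is negative, and at most
$\text{rank}\cdot(\text{slope}+1)$ independent sections otherwise. So only $O(m)$
terms contribute, and each is $O(m^{r})$. It follows that $\dim Z_0=r+1=\dim W$.

Let $\nu\colon Z\to Z_0$ be the normalization. At each of its points, $W$ is a
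smooth analytic branch of $Z_0$. Hence the inclusion $W\subset Z_0$ lifts to an
open embedding $W\subset Z$ of complex spaces. In particular, $\sigma$ lifts to a
section $\tau\colon C\to Z$, which is algebraic because $C$ is projective. The
morphism $Z\to C$ is smooth along $\tau(C)$, and $\tau^*T_{Z/C}\cong\cG|_C$. Thus
$\nu$ and $\tau$ satisfy conditions (1)--(3) of Proposition \ref{prop-bend}.

\smallskip
\noindent\emph{Step 3: reduction modulo $p$.}
Spread $C\subset X\subset\PP^N$, $Z$, $\nu$ and $\tau$ out over the spectrum $S$
of a finitely generated subring of $\C$. After shrinking $S$, the family
$C_S\to S$ is smooth with connected geometric fibers, $\nu$ is finite, and
conditions (1)--(3) hold on every geometric fiber with the same $r$, $\mu$ and
$\deg M$.

The scheme of nonconstant morphisms $\PP^1_S\to X_S$ of degree at most $\beta$ is
of finite type over $S$. So the image of its evaluation map meets $C_S$ in a
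constructible set. By Proposition \ref{prop-bend}, this set is dense in the fiber
of $C_S$ over every closed point of $S$. Closed points are dense in $S$, so the
set is dense in the irreducible scheme $C_S$. It therefore contains a nonempty
open subset. Hence all but finitely many complex points of $C$ lie in $\Lambda$.
\end{proof}

For a line bundle $L$, let $J^1(L)\cong\V_L^\vee\otimes L$ be the reflexive sheaf
of $1$-jets. H\"oring \cite{Hor12} proved that $\Omega_X\otimes L$ is generically
nef apart from birational scrolls. For the jet sheaf there are no exceptions.

\begin{cor}
Let $L$ be an ample line bundle on a normal projective variety of dimension
$n\ge2$. Then $\mu_\gamma^{\min}(J^1(L))\ge0$ for every product $\gamma$ of $n-1$
ample divisors.
\end{cor}

\begin{proof}
We have $\mu^{\min}_\gamma(J^1(L))=L\cdot\gamma-\mu_\gamma^{\max}(\V_L)$ and
$\ell(L)\ge1$.
\end{proof}

\section{Miyaoka--Yau inequality and the equality case}\label{sec-MY}

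\subsection{Varieties with nef anticanonical divisor}

\begin{thm}\label{thm-mixed}
Let $X$ be a uniruled projective klt variety of dimension $n\ge2$ with $-K_X$
nef. Let $L$ be a nef divisor, and let $\Omega$ be a product of $n-2$ nef
divisors. Then
\begin{equation}\label{eq-mixed}
\ell(L)\,\bigl(c_1(X)^2-2\hc(X)\bigr)\cdot\Omega\le c_1(X)\cdot L\cdot\Omega .
\end{equation}
For $L=-K_X$, this is \eqref{eq-main-nef}.
\end{thm}

\begin{proof}
By continuity we may assume that the factors of $\Omega$ are ample. Set
$P\coloneqq(c_1(X)^2-2\hc(X))\cdot\Omega$. The right-hand side of
\eqref{eq-mixed} is nonnegative, so we may assume that $P>0$. If $A$ is ample,
then $\ell(L)\le\ell(L+\varepsilon A)$ for rational $\varepsilon>0$. Letting
$\varepsilon\to0$, we see that it suffices to treat ample $L$.

Set $d=L^2\cdot\Omega$, and take slopes of $\V_L$ with respect to $L\cdot\Omega$.
Then $(n+1)\mu=c_1(X)\cdot L\cdot\Omega$. The Hodge index theorem gives
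$c_1(X)^2\cdot\Omega\le(n+1)^2\mu^2/d$. Since $\mu^{\min}\ge0$ by Theorem
\ref{thm-lower} (1), Theorem \ref{thm-Langer} yields
\begin{align*}
(n+1)P&=c_1(X)^2\cdot\Omega-\bigl(2(n+1)\hc(X)-nc_1(X)^2\bigr)\cdot\Omega\\
&\le\frac{(n+1)^2}{d}\bigl(\mu^2+(\mu^{\max}-\mu)\mu\bigr)
=(n+1)^2\mu\,\frac{\mu^{\max}}{d}.
\end{align*}
Finally, $\mu^{\max}/d\le1/\ell(L)$ by Theorem \ref{thm-slope}.
\end{proof}

Without any assumption on $K_X$, one still obtains an inequality with a
correction term.

\begin{cor}
Let $L$ be an ample divisor on a projective klt variety $X$ of dimension $n\ge2$.
Then
\[
\bigl(2(n+1)\hc(X)-nc_1(X)^2\bigr)\cdot L^{n-2}\ge
-n\Bigl(\frac{n+1}{\ell(L)}+\frac{K_X\cdot L^{n-1}}{L^n}\Bigr)^2L^n .
\]
\end{cor}

\begin{proof}
Take slopes of $\V_L$ with respect to $L^{n-1}$. From
$(n+1)\mu\le n\mu^{\max}+\mu^{\min}$ we get
$\mu-\mu^{\min}\le n(\mu^{\max}-\mu)$. By Theorem \ref{thm-slope},
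\[
0\le(n+1)(\mu^{\max}-\mu)\le\frac{n+1}{\ell(L)}L^n+K_X\cdot L^{n-1}.
\]
Now apply Theorem \ref{thm-Langer}.
\end{proof}

\subsection{Fano varieties and the delta invariant}

\begin{thm}\label{thm-delta}
Let $X$ be a klt Fano variety of dimension $n\ge2$, and set
$\kappa\coloneqq\frac{n+1}{\ell(X)}-1$. Then $\kappa\ge0$ and
\[
\bigl(2(n+1)\hc(X)-nc_1(X)^2\bigr)\cdot c_1(X)^{n-2}
\ge-\bigl(1-\delta'(X)\bigr)\kappa\,c_1(X)^n .
\]
If $\kappa=0$, then $\V_{-K_X}$ is semistable with respect to $-K_X$.
\end{thm}

\begin{proof}
Take slopes of $\V_{-K_X}$ with respect to $c_1(X)^{n-1}$, so that
$(n+1)\mu=c_1(X)^n$. We have
\[
0\le\mu^{\max}-\mu\underset{\text{(Thm. \ref{thm-slope})}}{\le}\kappa\mu,
\qquad
0\le\mu-\mu^{\min}\underset{\text{(Thm. \ref{thm-lower})}}{\le}
\bigl(1-\delta'(X)\bigr)\mu .
\]
All assertions follow from these bounds and Theorem \ref{thm-Langer}.
\end{proof}

\begin{thm}\label{thm-Fano}
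Let $X$ be a klt Fano variety of dimension $n\ge2$. Then \eqref{eq-main} holds,
with equality if and only if $X\cong\PP^n$.
\end{thm}

\begin{proof}
With $\ell=\ell(X)$ and $\kappa$ as above, we have the identity
\[
2\ell\,\hc-(\ell-1)c_1^2
=\frac{\ell}{n+1}\bigl(2(n+1)\hc-nc_1^2+\kappa c_1^2\bigr).
\]
By Theorem \ref{thm-delta}, the left-hand side of \eqref{eq-main} is therefore at
least $\frac{\ell}{n+1}\delta'(X)\kappa\,c_1(X)^n\ge0$. Equality clearly holds
for $\PP^n$.

Conversely, assume equality. Since $\delta(X)>0$ \cite{BJ20}, we get $\kappa=0$.
So $\ell=n+1$, the sheaf $\V_{-K_X}$ is semistable, and the usual Miyaoka--Yau
equality holds. By \cite[Theorem 1.3]{GKP22}, a klt variety with nef
anticanonical divisor and these last two properties is a quotient of $\PP^n$ or
of an abelian variety by a finite group acting freely in codimension one. As $X$
is Fano, we have a quotient map $\pi\colon\PP^n\to X=\PP^n/G$ with
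$G\subset\operatorname{PGL}_{n+1}(\C)$ and $\pi^*K_X=K_{\PP^n}$.

Suppose that $G$ contains an element $g$ of order $m\ge2$. In suitable
coordinates, $g=\operatorname{diag}(\zeta^{a_0},\dots,\zeta^{a_n})$, where
$\zeta$ is a primitive $m$-th root of unity, $0=a_0\le\dots\le a_n\le m-1$ and
$a_n>0$. For a point $x\in\PP^n$ with nonzero coordinates, consider
\[
f\colon\PP^1\to\PP^n,\qquad f(t)=[t^{a_0}x_0:\dots:t^{a_n}x_n].
\]
Then $f(1)=x$, $\deg f^*\cO(1)=a_n$, and $f(\zeta t)=g\,f(t)$. Hence $\pi\circ f$
factors through $t\mapsto t^m$. So $\pi(x)$ lies on a rational curve of
anticanonical degree at most $(n+1)a_n/m<n+1$. This contradicts $\ell=n+1$.
Therefore $G$ is trivial.
\end{proof}

\subsection{Uniformization in the equality case}

\begin{thm}\label{thm-equality}
Let $X$ be a uniruled projective manifold of dimension $n\ge2$ with $-K_X$ nef.
Set $\ell=\ell(X)$, and let $\Omega$ be a product of $n-2$ ample divisors. Then
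\begin{equation}\label{eq-equality}
\bigl(2\ell c_2(X)-(\ell-1)c_1(X)^2\bigr)\cdot\Omega=0
\end{equation}
if and only if a finite \'etale cover of $X$ is a $\PP^{\ell-1}$-bundle over an
abelian variety.
\end{thm}

\begin{proof}
Both conditions are unchanged by finite \'etale covers.

Suppose first that $\pi\colon X\to Y$ is a $\PP^{\ell-1}$-bundle over an abelian
variety. The obstruction to lifting its structure group to
$\operatorname{SL}_\ell$ lies in $H^2(Y,\Z/\ell)$, and it is killed by pulling
back along multiplication by $\ell$. So we may assume that $X=\PP(E)$ with
$\det E$ trivial. Then $\cO_X(-K_X)=\cO_{\PP(E)}(\ell)$, so $E$ is nef. Hence $E$
is numerically flat, and $c_2(E)\equiv0$ by \cite[Corollary 1.19]{DPS94}. The
relative Euler sequence gives $c(X)=c(\pi^*E^\vee\otimes\cO(1))$. Therefore
\[
2\ell c_2(X)-(\ell-1)c_1(X)^2=2\ell\,\pi^*c_2(E)\equiv0 .
\]

Conversely, assume \eqref{eq-equality}. If $c_1(X)^2\cdot\Omega=0$, then
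$c_2(X)\cdot\Omega=0$. By \cite[Theorem 1.8]{Ou23}, a finite \'etale cover of $X$
is then an abelian variety or a $\PP^1$-bundle over one. Since $X$ is uniruled,
the second case occurs, and $\ell=2$. From now on we assume that
$c_1(X)^2\cdot\Omega>0$.

By the theorem of Cao--H\"oring \cite{CH19}, after a finite \'etale cover there
is a smooth morphism $\pi\colon X\to Y$ with rationally connected fibers onto a
projective manifold with $K_Y\equiv0$. Let $k$ be the dimension of the fibers. We
have $k\ge1$ because $X$ is uniruled.

\smallskip
\noindent\emph{Step 1: the Harder--Narasimhan filtration.}
We claim that for some ample $L$ there is an exact sequence
\begin{equation}\label{eq-two-step}
0\longrightarrow\cF\longrightarrow\V_L\longrightarrow\cQ\longrightarrow0
\end{equation}
in which $\cF$ has rank $\ell$ and is $(L\cdot\Omega)$-semistable, and $\cQ$ is
torsion-free, possibly zero, with $c_1(\cQ)\equiv0$.

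Write $c=c_1(X)$ and $\langle D,D'\rangle=D\cdot D'\cdot\Omega$. By the Hodge
index theorem, this form is nondegenerate on $N^1(X)_\R$ and has exactly one
positive eigenvalue. Fix an ample divisor $A$. For rational $\varepsilon>0$, set
$L=c+\varepsilon A$ and $d=\langle L,L\rangle$. Let $\cG_1,\dots,\cG_s$ be the
Harder--Narasimhan quotients of $\V_L$ with respect to $L\cdot\Omega$, and let
$r_i=\rk\cG_i$. Write
\[
c_1(\cG_i)=r_ix_iL+D_i,\qquad\langle D_i,L\rangle=0 .
\]
Then $0\le x_i\le1/\ell(L)\le1/\ell$ by Theorems \ref{thm-lower} and
\ref{thm-slope}, and $d\sum r_ix_i=\langle c,L\rangle$. The Bogomolov--Gieseker
inequality \cite[Theorem 3.2]{Lan04} for the $\cG_i$ gives
\[
\frac{\langle c,c\rangle}{\ell}
\underset{\eqref{eq-equality}}{=}\sum_i2\ch_2(\cG_i)\cdot\Omega
\le d\sum_ir_ix_i^2+\sum_i\frac{\langle D_i,D_i\rangle}{r_i}.
\]
We rewrite this as
\[
d\sum_ir_ix_i\Bigl(\frac1\ell-x_i\Bigr)
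+\sum_i\frac{-\langle D_i,D_i\rangle}{r_i}
\le\frac{\varepsilon\langle c,A\rangle}{\ell}.
\]
Every term on the left is nonnegative.

Choose a sequence $\varepsilon\to0$ along which $s$ and the $r_i$ are constant
and the $x_i$ converge. Since $d\to\langle c,c\rangle>0$, each $x_i$ tends to $0$
or to $1/\ell$. Moreover, the form is uniformly negative definite on $L^\perp$
for small $\varepsilon$, so $D_i\to0$. Hence $c_1(\cG_i)$ tends to $0$ or to
$r_ic/\ell$. These classes lie in a lattice, so they equal their limits for small
$\varepsilon$. The slopes of the $\cG_i$ are strictly decreasing, and their first
Chern classes add up to $c\not\equiv0$. Therefore $s\le2$, $r_1=\ell$ and
$c_1(\cG_1)\equiv c$. This proves the claim with $\cF=\cG_1$.

\smallskip
\noindent\emph{Step 2: the fibers of $\pi$.}
Let $\cW\subset\V_L$ be the preimage of $T_{X/Y}$. It is a subbundle of rank
$k+1$ with quotient $\pi^*T_Y$. Take a very free rational curve in a fiber of
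$\pi$. It is free in $X$. Let $f\colon\PP^1\to X$ be a general deformation of it.
Then $f$ still maps into a fiber, and $f^*T_{X/Y}$ is ample. By
\cite[II.3.7]{Kol96}, the sheaf $\cQ$ is locally free along the image of $f$.

The extension $0\to\cO_{\PP^1}\to f^*\cW\to f^*T_{X/Y}\to0$ does not split.
Indeed, its pullback by $T_{\PP^1}\to f^*T_{X/Y}$ is the canonical extension of
$(\PP^1,f^*L)$, and $\deg f^*L\neq0$. It follows that $f^*\cW$ is ample: a
surjection onto $\cO_{\PP^1}(a)$ with $a\le0$ would be nonzero on $\cO_{\PP^1}$
and would split the extension.

On the other hand, $f^*\V_L$ is nef. So $f^*\cQ$ is nef of degree zero, hence
trivial. Thus $f^*\cW\to f^*\cQ$ is zero. The curves $f$ cover a dense subset of
$X$, so $\cW\subset\cF$. In particular, $k+1\le\ell$.

Consequently, every rational curve through a very general point of a very general
fiber has anticanonical degree at least $k+1$. By
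Cho--Miyaoka--Shepherd-Barron \cite[Corollary 0.4]{CMSB02}, a uniruled projective
$k$-fold with this property is $\PP^k$. All fibers are isomorphic, since $\pi$ is
locally trivial \cite{CH19}. The lines in the fibers show that $\ell=k+1$. Hence
$\pi$ is a $\PP^{\ell-1}$-bundle, and $\cW=\cF$.

\smallskip
\noindent\emph{Step 3: the base.}
Set $m=\dim Y$. If $m\le1$, then $Y$ is an abelian variety, so let $m\ge2$. By
Theorem \ref{thm-lower} (1), the quotient $\pi^*T_Y$ of $T_X$ is semistable of
slope zero for every ample polarization. Hence $\pi^*c_2(Y)\cdot\Omega'\ge0$ for
every product $\Omega'$ of $n-2$ nef divisors. From \eqref{eq-equality} and
\eqref{eq-two-step} we get
\[
0=\underbrace{\bigl(2\ell c_2(\cF)-(\ell-1)c_1(\cF)^2\bigr)\cdot\Omega}
_{\ge0\text{ by semistability}}+2\ell\,\pi^*c_2(Y)\cdot\Omega .
\]
So $\pi^*c_2(Y)\cdot\Omega=0$. Each factor of $\Omega$ stays ample after
subtracting a small multiple of any nef divisor. By multilinearity,
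$\pi^*c_2(Y)\cdot\Omega'=0$ for every $\Omega'$ as above. Taking
$\Omega'=A^k\cdot\pi^*B^{m-2}$ with $B$ ample on $Y$, we find
$c_2(Y)\cdot B^{m-2}=0$. Since also $c_1(Y)\equiv0$, Yau's theorem \cite{Yau77}
shows that $Y$ has a finite \'etale cover by an abelian variety. Pulling $\pi$
back to this cover completes the proof.
\end{proof}

\subsection{Outlook}

One question remains open here. Fix $\iota\ge2$, use only the polarization
$-K_X$, and consider Fano manifolds of pseudoindex $\iota$ other than projective
space. What is the largest $\lambda$ such that all of them satisfy
\[
\bigl(2\lambda c_2(X)-(\lambda-1)c_1(X)^2\bigr)\cdot c_1(X)^{n-2}\ge0\,?
\]
Theorem \ref{thm-Fano} and Example \ref{ex-bundle} give
$\iota\le\lambda\le\iota+1+\frac1{\iota-1}$. We do not know the exact value.

\section{Examples}\label{sec-examples}

\subsection{Sharpness of the constant}

\begin{ex}
Let $3\le\ell\le n+1$, and let $X$ be the product of $\PP^{\ell-1}$ and an
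abelian variety of dimension $n+1-\ell$. Then equality holds in
\eqref{eq-main-nef} for all ample $H_i$, while
$c_1(X)^2\cdot H_1\cdots H_{n-2}>0$. So the constant cannot be improved.

If $2\ell\le n+2$, it cannot be improved for Fano manifolds either. Take
$X=\PP^{\ell-1}\times\PP^{n+1-\ell}$ with hyperplane classes $\xi$ and $h$. Then
$\ell(X)=\ell$, and equality holds in \eqref{eq-main-nef} for the product
$\xi^{\ell-3}h^{n+1-\ell}$.
\end{ex}

The next example shows that, even for the anticanonical polarization in large
dimension, the constant is governed by $\ell$ and not by $n$.

\begin{ex}\label{ex-bundle}
Fix $\ell\ge2$. For $m\ge\ell$, set $d=m+1-\ell$ and
\[
X=\PP_{\PP^m}\bigl(\cO^{\oplus(\ell-1)}\oplus\cO(d)\bigr),\qquad n=m+\ell-1 .
\]
Let $\xi$ be the tautological class and $h$ the pullback of the hyperplane class.
Then $A=\xi+h$ is ample and $-K_X=\ell A$. Lines in the fibers have $A$-degree
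one, so both $\ell(X)$ and the pseudoindex equal $\ell$. The Euler sequences give
\[
c_1(X)^2-2c_2(X)=(\ell-1)\xi^2+(\xi-dh)^2+(m+1)h^2 ,
\]
and $\xi^{n-j}h^j=d^{m-j}$ for $0\le j\le m$.

Let $m\to\infty$, so that $n/d\to1$. By the binomial theorem, each of the numbers
\[
A^n,\qquad\xi^2A^{n-2},\qquad d\,\xi hA^{n-2},\qquad d^2h^2A^{n-2}
\]
is asymptotic to $d^m\sum_{j\ge0}1/j!$. Hence
\[
\lim_{m\to\infty}
\frac{\bigl(c_1(X)^2-2c_2(X)\bigr)\cdot c_1(X)^{n-2}}{c_1(X)^n}
=\frac{\ell-1}{\ell^2}.
\]
Theorem \ref{thm-Fano} bounds this ratio by $1/\ell$. For large $m$, inequality
\eqref{eq-main} becomes false if $\ell$ is replaced by any fixed number greater
than $\ell^2/(\ell-1)=\ell+1+\frac1{\ell-1}$.
\end{ex}

\subsection{Weighted projective spaces}

\begin{ex}\label{ex-wps}
Let $X=\PP(1,\dots,1,q,\dots,q)$, where the weight $1$ occurs $a\ge2$ times and
the weight $q\ge2$ occurs $b\ge1$ times. Set $w=a+qb$, and note that $n+1=a+b$.
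The ample line bundle $\cO_X(q)$ embeds $X$ as a cone over a Veronese variety, so
$X$ is covered by lines. Hence $\ell(X)=w/q$. The Euler sequence gives
$\V_{-K_X}\cong\cO_X(1)^{\oplus a}\oplus\cO_X(q)^{\oplus b}$, so the bound of
Theorem \ref{thm-slope} is attained.

Moreover, by \cite[Subsection 3.2]{HI26a},
\[
\delta(X)=\frac{n+1}{w},\qquad
\frac{\bigl(2(n+1)\hc(X)-nc_1(X)^2\bigr)\cdot c_1(X)^{n-2}}{c_1(X)^n}
=-\frac{ab(q-1)^2}{w^2}.
\]
Since $1-\delta(X)=b(q-1)/w$ and $\frac{n+1}{\ell(X)}-1=a(q-1)/w$, equality holds
in Theorem \ref{thm-delta}.
\end{ex}

\end{document}
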